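\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[english]{babel}
\usepackage{hyperref}
\allowdisplaybreaks[4]

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{ass}[prop]{Assumption}

\newcommand{\BE}{{\mathbb{E}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CF}{{\mathcal{F}}}
\newcommand{\CG}{{\mathcal{G}}}
\newcommand{\CP}{{\mathcal{P}}}
\newcommand{\CX}{{\mathcal{X}}}
\newcommand{\ind}{{\mathbf{1}}}
\newcommand{\om}{{\omega}}
\newcommand{\Om}{{\Omega}}
\newcommand{\ep}{{\epsilon}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}

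\begin{document}
\numberwithin{equation}{section}

\title[Local limit theorem and transience]{Local Limit Theorem and Transience for Stationary Martingales and Random Walks in Ergodic Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every square integrable martingale with stationary ergodic increments and invertible covariance satisfies a local limit theorem in total variation. In particular, outside an event of small probability, it can be coupled with the corresponding Gaussian vector up to an error that does not grow with time. We also prove that a martingale with such increments is transient exactly when its covariance has rank at least three. No mixing, ellipticity or higher moment is assumed. We deduce that every connected ergodic conductance model on $\BZ^d$ with a finite second moment and an invertible diffusion matrix satisfies a quenched local limit theorem in total variation, and is transient if and only if $d\geq3$. This includes random walks on discrete point processes, as well as models for which the pointwise local limit theorem is false.
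\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
$~$\\

Most central limit theorems for random walks in random environments follow one plan. A change of coordinates turns the walk into a martingale with stationary ergodic increments, and the martingale central limit theorem is applied. For reversible environments this goes back to \cite{KV86} and \cite{DFGW89}; see \cite{Bi11} for a survey. The outcome describes the walk on the scale $\sqrt n$. It does not say how the probability is shared among individual sites, or whether the walk is transient.

These two questions have been approached through the geometry of the environment. An example is Rosenthal's work \cite{Ro10} on the walk that jumps, along coordinate lines, between consecutive points of an ergodic subset of $\BZ^d$; see also \cite{BR11} and \cite{Ku11}. There an isoperimetric inequality gives a heat kernel bound of order $n^{-d/2}$. This bound gives transience for $d\geq 3$ and, if the gaps have $2+\ep$ moments, it leads to the quenched central limit theorem. For supercritical percolation, transience was proved in \cite{GKZ93} and the local limit theorem in \cite{BH09}. For ergodic nearest neighbor conductances with $c\in L^p$ and $1/c\in L^q$, the local limit theorem is known when $1/p+1/q<2/d$ \cite{ADS16} and, for the variable speed walk, when $1/p+1/q<2/(d-1)$ \cite{BS22}. For long jumps see \cite{CKW24}, and for invariance principles under conditions of this type see \cite{BS20} and \cite{BCKW21}. These local theorems are uniform in the site, and in that form they cannot hold in general: even for bounded i.i.d.\ conductances, the return probability may be of larger order than $n^{-d/2}$ \cite{BBHK08}. For ballistic walks in i.i.d.\ environments, Berger, Cohen and Rosenthal \cite{BCR16} proved a local limit theorem in total variation. This form tolerates exceptional sites, and it is the one considered here.

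For martingales themselves, the known results are largely negative. El Machkouri and Voln\'y \cite{EV04} constructed bounded stationary martingale differences for which the pointwise local limit theorem fails and the central limit theorem is arbitrarily slow. Without stationarity, a martingale with bounded and uniformly elliptic increments can be recurrent in any dimension \cite{PPS13}. On the positive side, Conze \cite{Co99} and Schmidt \cite{Sc98} proved that a planar walk with stationary ergodic increments is recurrent whenever it obeys the central limit theorem.

We show that the local limit theorem in total variation, and transience in dimension three and higher, both follow from the stationary martingale structure alone. As far as we know, neither statement was available for general stationary martingales, or for ergodic conductances without further hypotheses of ellipticity, independence or geometry.

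\subsection{The Model}
$~$\\

We write $B(z,t)$ for the closed Euclidean ball and $B_t=B(0,t)$. The total variation norm is $\|\cdot\|_1$. For an invertible covariance matrix $D$, we denote by $g_t$ the density of $N(0,tD)$.

\begin{defn}\label{d:mart}
Let $T$ be an invertible, ergodic, measure preserving map of a standard Borel probability space $(\CX,\CF,\BP)$. Let $\CF_n=T^{-n}\CF_0$, $n\in\BZ$, be increasing and countably generated. Let $\xi_0$ be an $\CF_0$-measurable, square integrable vector in $\BR^d$ with $\BE[\xi_0|\CF_{-1}]=0$, and put $\xi_n=\xi_0\circ T^n$. The process defined by $M_0=0$ and $M_n-M_{n-1}=\xi_n$, $n\in\BZ$, is called a stationary martingale. Its covariance is $D=\BE[\xi_0\xi_0^{\top}]$.
\end{defn}

Next we describe the walks. Let $(\Om,\mathfrak B,Q)$ be a standard Borel probability space with an ergodic measure preserving action $(\theta_x)_{x\in\BZ^d}$. Let $\pi\geq0$ satisfy $\BE_Q\pi=1$, and put
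\[
\pi_\om(x)=\pi(\theta_x\om),\quad \CP(\om)=\{x:\pi_\om(x)>0\},\quad \Om_0=\{\pi>0\},\quad dP=\pi\,dQ.
\]
A measurable family of functions $f_\om(x,y)$ is \emph{covariant} if $f_{\theta_z\om}(x,y)=f_\om(x+z,y+z)$. Let $p_\om(x,y)$ be covariant transition probabilities on $\CP(\om)$. For $\om\in\Om_0$, the quenched law $P_\om$ is that of the Markov chain $(X_n)$ started at $0$. The annealed law is $\BP=P\otimes P_\om$. We often omit the index $\om$.

\begin{ass}\label{a:gen}
$~$
\begin{enumerate}
\item Almost surely, $p_\om$ is irreducible on $\CP(\om)$ and $\pi_\om$ is an invariant measure for it. Moreover $\BE|X_1|<\infty$.
\item There is a covariant $\Psi_\om:\CP(\om)^2\to\BR^d$ with $\Psi(x,y)+\Psi(y,z)=\Psi(x,z)$ and $E_\om\Psi(0,X_1)=0$, for which $D=\BE[\Psi(0,X_1)\Psi(0,X_1)^\top]$ is finite and invertible.
\item The corrector $\chi(x,y)=\Psi(x,y)-(y-x)$ is sublinear on average: for $P$-almost every $\om$ and every $\ep>0$,
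\[
\#\{x\in\CP(\om)\cap B_n:|\chi(0,x)|>\ep n\}=o(n^d).
\]
\end{enumerate}
\end{ass}

By irreducibility and ergodicity, the period $r$ of the chain is deterministic. We denote by $\CP_n(\om)$ the cyclic class that contains $X_n$.

Our main examples are reversible. Their jumps may be unbounded and their conductances may vanish.

\begin{ass}\label{a:rev}
There are covariant conductances $c_\om(x,y)=c_\om(y,x)\geq 0$ with $\pi_\om(x)=\sum_yc_\om(x,y)$ and $p_\om(x,y)=c_\om(x,y)/\pi_\om(x)$. Almost surely, the edges of positive conductance form a connected graph on $\CP(\om)$. Moreover $\BE|X_1|^2<\infty$.
\end{ass}

In this case the diffusion matrix is the symmetric matrix $D$ given by
\begin{equation}\label{e:var}
v\cdot Dv=\inf_{h\in L^\infty(Q)}\BE\Big[\big(v\cdot X_1+h(\theta_{X_1}\om)-h(\om)\big)^2\Big].
\end{equation}

\subsection{Main Results}
$~$\\

(1) Martingales. Let $\mu_n$ be the conditional law of $M_n$ given $\CF_0$. Since $M_n$ may live on a lattice, some smoothing is needed before it is compared with a density. The point of the first theorem is that the smoothing does not depend on $n$.

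\begin{thm}\label{t:mllt}
Let $M$ be a stationary martingale with invertible covariance, and put $\Delta^m_n=\|\mu_n*g_m-g_{n+m}\|_1$. There are positive numbers $\ep_m\to0$ such that for every integer $m\geq1$,
\begin{equation}\label{e:mllt}
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\Delta_n^m\leq\ep_m\quad\text{a.s.},\qquad\quad
\limsup_{n\to\infty}\BE\Delta^m_n\leq3\ep_m .
\end{equation}
In particular, for every $\ep>0$ there is $K<\infty$ such that, for every $n\geq1$, $M_n$ can be coupled with a vector $G_n$ of law $N(0,nD)$ so that $|M_n-G_n|\leq K$ with probability at least $1-\ep$.
\end{thm}

The central limit theorem is the same coupling statement with $o(\sqrt n)$ in place of $K$.

\begin{thm}\label{t:polya}
Let $M$ be a stationary martingale with covariance $D$. If $D$ has rank at most $2$, then $\liminf_{n\to\infty}|M_n|=0$ almost surely. If $D$ has rank at least $3$, then almost surely $|M_n|\to\infty$ as $n\to\infty$, and for every $\ep>0$ we have $|M_{-n}|\geq n^{1/2-\ep}$ for all large $n$.
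\end{thm}

The recurrent half is the theorem of Conze and Schmidt. The transient half is new.

\medskip

(2) Random walks. Here the local limit theorem needs no smoothing, and it holds at all large times in almost every environment.

\begin{thm}\label{t:walk}
Under Assumption \ref{a:gen}, for $P$-almost every $\om$,
\begin{equation}\label{e:llt}
\lim_{n\to\infty}\ \sum_{x\in\CP_n(\om)}\big|P_\om(X_n=x)-r\,\pi_\om(x)\,g_n(x)\big|=0 .
\end{equation}
The walk is recurrent if $d\leq 2$ and transient if $d\geq3$.
\end{thm}

\begin{thm}\label{t:rev}
Suppose that Assumption \ref{a:rev} holds and let $D$ be given by \eqref{e:var}. If $D$ is invertible, then Assumption \ref{a:gen} holds with this $D$, and hence so does Theorem \ref{t:walk}. If $D$ has rank at least $3$, invertible or not, then the walk is transient in almost every environment.
\end{thm}

A hypothesis on $D$ is necessary. The annealed limit of $X_n/\sqrt n$ is $N(0,D)$ \cite{DFGW89}, and it has no density when $D$ is singular. The uniform spanning tree of $\BZ^3$ satisfies Assumption \ref{a:rev} and has one end \cite{Pe91}, so it is recurrent.

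For the last statement, recall the model of \cite{Ro10}. The set $\CP(\om)\subset\BZ^d$ is nonempty and ergodic under each coordinate shift. The walk chooses one of the $2d$ coordinate directions $e$ uniformly and jumps to the next point of $\CP(\om)$ in that direction. The length of this jump from the origin is denoted by $f_e$.

\begin{cor}\label{c:ex}
The conclusions of Theorem \ref{t:walk} hold in each of the following cases, with conductances normalized so that $\BE_Q\pi=1$.
\begin{enumerate}
\item The walk on a discrete point process, if its graph is connected and $\BE_Pf_e^2<\infty$ for every direction $e$.
\item Ergodic conductances with $\BE_Q\sum_xc(0,x)(1+|x|^2)<\infty$ and $\BE_Q[1/c(0,e)]<\infty$ for every unit vector $e$.
\item The walk on the infinite cluster of i.i.d.\ nearest neighbor conductances with finite mean and $Q(c>0)>p_c(d)$, where $d\geq2$.
\item Ergodic, elliptic, balanced nearest neighbor environments that have an invariant density $\pi$, such as those of \cite{La82}.
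\end{enumerate}
\end{cor}

Case (3) contains the examples of \cite{BBHK08}, so \eqref{e:llt} cannot be improved to uniform convergence. Connectedness in (1) is not automatic: the set $\{x\in\BZ^2:x_1+x_2\text{ even}\}$ has two components.

Let us indicate the ideas. The law of a martingale differs from a solution of the heat equation by a parabolic singular integral of an error term, and the ergodic theorem makes this term small in $L^1$. Estimating the integral in $L^1$ costs a factor $\log n$, which cannot be afforded without a rate. However, singular integrals are of weak type $(1,1)$, and a probability density that is close to a Gaussian in measure is close to it in $L^1$. Singular integrals were used to perturb the heat equation by Stroock and Varadhan \cite{SV79}. The combination of a weak type estimate with positivity comes from geometric measure theory, namely from Allard \cite{Al86} and from De Philippis and Rindler \cite{DR16}. For transience we look backwards in time from the moment of a possible return. Seen from there, the ergodic theorem controls the conditional covariance on all scales at once.

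\medskip

\textbf{Structure of the paper.} Section \ref{s:env} contains the standard ergodic facts that we need. Theorems \ref{t:mllt} and \ref{t:polya} are proved in Sections \ref{s:mllt} and \ref{s:trans}. Section \ref{s:corr} treats the corrector and proves Theorem \ref{t:rev}. Theorem \ref{t:walk} and Corollary \ref{c:ex} are proved in Section \ref{s:llt}. Section \ref{s:open} lists open problems, and the Appendix verifies the weak type estimate.

\section{The Environment Seen From The Random Walk}\label{s:env}

Nothing in this section is new. For the ergodic theorems we refer to \cite{Kr85}.

In the setting of Definition \ref{d:mart}, the operator $f\mapsto\BE[f\circ T|\CF_0]$ contracts both $L^1(\CF_0)$ and $L^\infty(\CF_0)$, and its $n$-th power is $f\mapsto\BE[f\circ T^n|\CF_0]$. The theorems of Dunford--Schwartz and of Birkhoff give, for $f\in L^1(\CF_0)$,
\begin{equation}\label{e:time}
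\frac1N\sum_{n=0}^{N-1}\BE[f\circ T^n|\CF_0]\longrightarrow\BE f\qquad\text{a.s.\ and in }L^1 .
\end{equation}
By Birkhoff's theorem, the hypotheses of the martingale central limit theorem hold under almost every regular conditional law $\BP(\cdot|\CF_0)$; see \cite{DL01}. Together with \eqref{e:time}, this shows that almost surely
\begin{equation}\label{e:clt}
\text{Law}\big(M_n/\sqrt n\,\big|\,\CF_0\big)\Longrightarrow N(0,D),\qquad \frac1n\BE\big[|M_n|^2\big|\CF_0\big]\longrightarrow\tr D .
\end{equation}
The second convergence also holds in $L^1$.

For $f\in L^1(Q)$, the spatial ergodic theorem gives, $Q$-almost surely,
\begin{equation}\label{e:space}
R^{-d}\sum_xf(\theta_x\om)\varphi(x/R)\longrightarrow\BE_Qf\int\varphi\qquad (R\to\infty),
\end{equation}
simultaneously for all indicators of balls $\varphi$ and all continuous $\varphi$ with Gaussian decay.

\begin{lem}\label{l:env}
Suppose that parts (1) and (2) of Assumption \ref{a:gen} hold, with $D$ possibly singular. Then $M_n=\Psi(0,X_n)$ extends to a stationary martingale with covariance $D$, for which conditioning on $\CF_0$ gives the quenched law.
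\end{lem}

\begin{proof}
The pairs $(\theta_{X_n}\om,X_n-X_{n-1})$ form a Markov chain whose transitions depend only on the first coordinate. The chain is stationary, because
\[
\BE f(\theta_{X_1}\om)=\BE_Q\Big[f\sum_x\pi_\om(-x)p_\om(-x,0)\Big]=\BE_Pf .
\]
We extend it to all $n\in\BZ$ and use its natural filtration. The indicator of an invariant event is almost surely equal to $\ind_A(\theta_{X_n}\om)$ for all $n$, for some $A\subset\Om_0$. By irreducibility, $\ind_A(\theta_x\om)$ is then constant over $x\in\CP(\om)$. This constant is a shift invariant function of $\om$, hence deterministic. So the chain is ergodic. Covariance and additivity of $\Psi$ make $M_n-M_{n-1}$ a fixed function of the $n$-th pair, and $E_\om\Psi(0,X_1)=0$ is the martingale property.
\end{proof}

Let $\bar p^{\,n}=\frac1r\sum_{i=0}^{r-1}p^{n+i}$. The next lemma is the entropy argument of \cite{KV83}, in the form used in \cite{BDKY15}.

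\begin{lem}\label{l:02}
Under Assumption \ref{a:gen}(1), for $P$-almost every $\om$ and every $y\in\CP(\om)$, we have $\|\bar p^{\,n}(0,\cdot)-\bar p^{\,n}(y,\cdot)\|_1\to0$.
\end{lem}

\begin{proof}
Let $H_n=-\BE\log p^n(0,X_n)$. Comparison with the distribution proportional to $e^{-|x|/n}$, together with $\BE|X_n|\leq Cn$, gives $H_n\leq d\log n+C$. By stationarity, the mean quenched mutual information of $X_k$ and $X_n$ is $H_n-H_{n-k}$. By Pinsker's inequality,
\[
\BE\,\|p^{n-k}(X_k,\cdot)-p^n(0,\cdot)\|_1^2\leq2(H_n-H_{n-k}).
\]
The right hand side tends to $0$ along a subsequence, and the norm on the left is nonincreasing in $n$. Hence, almost surely, $\|p^{n-k}(y,\cdot)-p^n(0,\cdot)\|_1\to0$ whenever $p^k(0,y)>0$.

Take $y=0$. The integers $k$ with $\|p^{n+k}(0,\cdot)-p^n(0,\cdot)\|_1\to0$ form a group that contains all possible return times, so this group contains $r$. Therefore $\|\bar p^{\,n+1}(0,\cdot)-\bar p^{\,n}(0,\cdot)\|_1\to0$, and the lemma follows by irreducibility.
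\end{proof}

\section{Local Limit Theorem For Martingales}\label{s:mllt}

In this section we prove Theorem \ref{t:mllt}. A linear change of coordinates does not affect $\Delta_n^m$, so we take $D=I$. Constants depend only on $d$. We write $|\cdot|$ also for the product of counting and Lebesgue measure on $\BZ\times\BR^d$. The following estimate is proved in the Appendix.

\begin{prop}\label{p:weak}
Let $w_1,\ldots,w_N\in L^1\cap L^2(\BR^d)$, let $1\leq a,b\leq d$, and put $W_j=\sum_{i=1}^j\partial_a\partial_bg_{j-i+1/2}*w_i$. Then for every $\lambda>0$,
\[
\big|\{(j,x):1\leq j\leq N,\ |W_j(x)|>\lambda\}\big|\leq\frac C\lambda\sum_{i=1}^N\|w_i\|_1 .
\]
\end{prop}

For a centered probability measure $\mu$ with a finite second moment, define a matrix valued function $\Theta_\mu$ and a number $\rho(\mu)$ by
\[
\Theta_\mu(x)=\int\!\!\int_0^1(1-s)\,yy^\top g_{1/2}(x-sy)\,ds\,\mu(dy),\qquad
\rho(\mu)=\|\Theta_\mu-\Theta_\gamma\|_1,
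\]
where $\gamma=N(0,I)$. Since $\mu$ is centered, Taylor's formula gives $g_{1/2}*\mu-g_{1/2}=\sum_{a,b}\partial_a\partial_b\Theta^{ab}_\mu$. The same holds for $\gamma$, and therefore
\begin{equation}\label{e:taylor}
g_1*\mu-g_2=\sum_{a,b}\partial_a\partial_bg_{1/2}*\big(\Theta^{ab}_\mu-\Theta^{ab}_\gamma\big).
\end{equation}

The main estimate holds for any martingale, stationary or not.

\begin{lem}\label{l:main}
Let $(S_j,\CG_j)_{j=0}^N$ be a square integrable martingale in $\BR^d$ with $S_0=0$. Let $\nu_j$ be the conditional law of $S_j-S_{j-1}$ given $\CG_{j-1}$, and let $f_j(x)=\BE g_1(x-S_j)$. Then
\[
\frac1N\sum_{j=1}^N\|f_j-g_{j+1}\|_1\leq C\sqrt\eta,\qquad\text{where}\quad\eta=\frac1N\sum_{j=1}^N\BE\rho(\nu_j).
\]
\end{lem}

\begin{proof}
We may assume $\eta\leq1$. Put $w_j(x)=\BE[(\Theta_{\nu_j}-\Theta_\gamma)(x-S_{j-1})]$. This function is bounded, and $\|w_j\|_1\leq\BE\rho(\nu_j)$. Conditioning on $\CG_{j-1}$ and using \eqref{e:taylor},
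\[
f_j-g_1*f_{j-1}=\BE\big[(g_1*\nu_j-g_2)(\cdot-S_{j-1})\big]=\sum_{a,b}\partial_a\partial_bg_{1/2}*w_j^{ab}.
\]
Since $f_0=g_1$, iteration gives
\[
f_j-g_{j+1}=\sum_{a,b}\sum_{i=1}^j\partial_a\partial_bg_{j-i+1/2}*w_i^{ab}.
\]
Let $V(\lambda)$ be the measure of the set $\{(j,x):1\leq j\leq N,\ g_{j+1}(x)-f_j(x)>\lambda\}$. Proposition \ref{p:weak} gives $V(\lambda)\leq CN\eta/\lambda$.

On the other hand $f_j\geq0$, so $g_{j+1}>\lambda$ on this set. We have $\int g_t^{1/2}=Ct^{d/4}$ and $\int g_t^{1+1/d}=Ct^{-1/2}$. By Markov's inequality,
\[
V(\lambda)\leq C\lambda^{-1/2}N^{1+d/4},\qquad V(\lambda)\leq C\lambda^{-1-1/d}N^{1/2}.
\]
Both $f_j$ and $g_{j+1}$ are probability densities, so $\|f_j-g_{j+1}\|_1=2\int(g_{j+1}-f_j)^+$. Substituting $\lambda=sN^{-d/2}$, we get
\[
\frac1N\sum_{j=1}^N\|f_j-g_{j+1}\|_1=\frac2N\int_0^\infty V(\lambda)\,d\lambda
\leq C\int_0^\infty\min\Big\{s^{-1/2},\frac\eta s,s^{-1-1/d}\Big\}\,ds .
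\]
Splitting the last integral at $\eta^2$ and $\eta^{-d}$ bounds it by $C\eta\log(e/\eta)\leq C\sqrt\eta$.
\end{proof}

\begin{lem}\label{l:rho}
Let $\rho_m$ be the value of $\rho$ at the conditional law of $M_m/\sqrt m$ given $\CF_0$. Then $\BE\rho_m\to0$.
\end{lem}

\begin{proof}
The map $y\mapsto\int_0^1(1-s)yy^\top g_{1/2}(\cdot-sy)\,ds$ is continuous from $\BR^d$ to $L^1$, with norm at most $C|y|^2$. Hence $\rho(\mu)\to0$ if $\mu$ converges weakly to $\gamma$ and its second moment converges to that of $\gamma$. By \eqref{e:clt}, $\rho_m\to0$ almost surely. Moreover $\rho_m\leq C(1+m^{-1}\BE[|M_m|^2|\CF_0])$, and the right hand side converges in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mllt}]
Fix $m$ and write $\Delta_n=\Delta_n^m$. Apply Lemma \ref{l:main} to $S_j=M_{jm}/\sqrt m$ under $\BP(\cdot|\CF_0)$. This gives, almost surely,
\begin{equation}\label{e:blocks}
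\frac1N\sum_{j=1}^N\Delta_{jm}\leq C\Big(\frac1N\sum_{j=0}^{N-1}\BE[\rho_m\circ T^{jm}|\CF_0]\Big)^{1/2}.
\end{equation}
To reach the other times, note that $\mu_{n-k}\circ T^k$ is the conditional law of $M_n-M_k$ given $\CF_k$. Hence, for $0\leq k\leq n/2$,
\begin{equation}\label{e:shift}
\Delta_n\leq\BE[\Delta_{n-k}\circ T^k|\CF_0]+\beta_n,\qquad\beta_n=\max_{k\leq n/2}\|\mu_k*g_{n-k+m}-g_{n+m}\|_1 .
\end{equation}
We have $\beta_n\to0$ almost surely. Indeed, if $k_n/n\to t\leq1/2$, then by \eqref{e:clt} the law $\mu_{k_n}$, rescaled by $\sqrt n$, converges weakly to $N(0,tI)$. Convolution with a Gaussian of variance close to $1-t$ turns this into convergence in $L^1$.

Use \eqref{e:shift} for $n=jm+k$, with $1\leq j\leq N$ and $0\leq k<m$. By \eqref{e:blocks} and Jensen's inequality,
\[
\frac1{Nm}\sum_{n=m}^{(N+1)m-1}\Delta_n\leq C\Big(\frac1{Nm}\sum_{t=0}^{Nm-1}\BE[\rho_m\circ T^t|\CF_0]\Big)^{1/2}+o(1).
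\]
By \eqref{e:time}, the first half of \eqref{e:mllt} holds with $\ep_m=C\sqrt{\BE\rho_m}+1/m$. Lemma \ref{l:rho} shows that $\ep_m\to0$.

Since $\Delta_n\leq2$, we may take expectations in the first half of \eqref{e:mllt}. Thus, for every large $n$, there is $k\leq n/2$ with $\BE\Delta_{n-k}\leq3\ep_m$. Taking expectations in \eqref{e:shift} gives the second half.

Finally, let $G$ and $G'$ have law $N(0,mD)$ and be independent of $M_n$ and of $G_n$, respectively. For large $n$ we can couple so that $M_n+G=G_n+G'$ with probability at least $1-2\ep_m$. On that event $|M_n-G_n|\leq|G|+|G'|$. We choose first $m$ and then $K$, and enlarge $K$ to cover the finitely many remaining $n$.
\end{proof}

\section{Transience and Recurrence}\label{s:trans}

\subsection{Rank at most two}
$~$\\

We use the following result.

\begin{thm}[\cite{Co99}, \cite{Sc98}]\label{t:cs}
Let $S_n$ have stationary ergodic increments in $\BR^2$. If $S_n/\sqrt n$ converges in law to a centered, possibly degenerate, Gaussian vector, then $\liminf|S_n|=0$ almost surely.
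\end{thm}

A stationary martingale takes its values in the range of $D$. So Theorem \ref{t:cs} and \eqref{e:clt} give the first assertion of Theorem \ref{t:polya}.

\subsection{Rank at least three}
$~$\\

After applying a linear map onto $\BR^3$, we may assume that $d=3$ and $D=I$. Let $F(x)=\exp(-\sqrt{1+|x|^2})$. The next lemma bounds the probability of approaching a target during one block of time. Its proof is Lindeberg's method, carried out with relative errors.

\begin{lem}\label{l:block}
There is a constant $C_0$ such that for every $L\geq4$ there is $\delta\in(0,\frac12)$ with the following property. Let $\zeta_1,\ldots,\zeta_m$ be square integrable martingale differences in $\BR^3$ for a filtration $(\CG_k)$. Put $V_k=\BE[\zeta_k\zeta_k^\top|\CG_{k-1}]$, $\lambda_k=\BE[|\zeta_k|^2\ind_{\{|\zeta_k|>\delta\}}|\CG_{k-1}]$ and
\[
H=\Big\{(1-\tfrac2L)I\leq\sum_kV_k\leq I,\quad\sum_k\lambda_k\leq\delta^2,\quad\max_k|\zeta_k|\leq\delta\Big\}.
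\]
Then for every $\CG_0$-measurable $x$,
\[
\BE\Big[F\big(\sqrt L\,(x+\zeta_1+\cdots+\zeta_m)\big)\ind_H\Big|\CG_0\Big]\leq C_0L^{-3/2}F(x).
\]
\end{lem}

\begin{proof}
Let $f=F(\sqrt L\,\cdot)$. For a matrix $\Gamma\geq0$, let $u(\Gamma,x)=\BE f(x+\Gamma^{1/2}Z)$, where $Z$ is standard Gaussian. The function $\log F$ is $1$-Lipschitz and has bounded second and third derivatives. Hence
\[
|\nabla_x^ju|\leq C_Lu\quad(j\leq3),\qquad e^{-\sqrt L|y|}\leq\frac{u(\Gamma,x+y)}{u(\Gamma,x)}\leq e^{\sqrt L|y|}.
\]
Put $Y_k=x+\sum_{i\leq k}\zeta_i$ and $\Gamma_k=I-\sum_{i\leq k}V_i$. Let $H^k$ be the event that $\Gamma_k\geq0$, $\sum_{i\leq k}\lambda_i\leq\delta^2$ and $\max_{i\leq k}|\zeta_i|\leq\delta$. The first two conditions are $\CG_{k-1}$-measurable. When they hold, $\tr V_k\leq\delta^2+\lambda_k\leq2\delta^2$. Evaluating $u$ and $\nabla^2u$ at $(\Gamma_k,Y_{k-1})$, Taylor's formula then gives
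\begin{align*}
\BE\big[u(\Gamma_k,Y_k)\ind_{\{|\zeta_k|\leq\delta\}}\big|\CG_{k-1}\big]&\leq u+\tfrac12\tr(V_k\nabla^2u)+C_Lu\,(\delta\tr V_k+\lambda_k/\delta),\\
u(\Gamma_{k-1},Y_{k-1})&\geq u+\tfrac12\tr(V_k\nabla^2u)-C_Lu\,\delta\tr V_k .
\end{align*}
In the first line we used $|\BE[\zeta_k\ind_{\{|\zeta_k|\leq\delta\}}|\CG_{k-1}]|\leq\lambda_k/\delta$. In the second we used that $u(\Gamma_{k-1},y)$ is the average of $u(\Gamma_k,y+V_k^{1/2}Z)$ over $Z$. This also gives $u\leq C_Lu(\Gamma_{k-1},Y_{k-1})$. It follows that, for a suitable $C_L$,
\[
u(\Gamma_k,Y_k)\,\ind_{H^k}\exp\Big(-C_L\sum_{i\leq k}(\delta\tr V_i+\lambda_i/\delta)\Big)
\]
is a supermartingale. Choose $\delta$ with $4C_L\delta\leq1$. On $H$, the exponential is then at least $e^{-1}$. Also $0\leq\Gamma_m\leq\frac2LI$ on $H$, so that $u(\Gamma_m,Y_m)\geq f(Y_m)\,\BE e^{-\sqrt2|Z|}$. Therefore
\[
\BE[f(Y_m)\ind_H|\CG_0]\leq Cu(I,x)\leq C\int e^{-\sqrt L|y|}e^{-|x-y|}\,dy\leq C_0L^{-3/2}F(x),
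\]
with constants that do not depend on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:polya} for rank at least three]
Fix $\ep\in(0,1)$, and an integer $L\geq4$ with $(C_0L^{-1/2})^\ep<e^{-2}$. Let $H_j$ be the event $H$ of Lemma \ref{l:block} for the differences $L^{-(j+1)/2}\xi_k$, $-L^{j+1}<k\leq-L^j$. Apply Birkhoff's theorem to $T^{-1}$. As $j\to\infty$, the sum of the $V_k$ tends almost surely to $(1-1/L)I$, while the sum of the $\lambda_k$ and the maximal difference tend to $0$. So $H_j$ holds for all large $j$. By Chebyshev's inequality and the Borel--Cantelli lemma, we also have $|M_{-L^i}|\leq iL^{i/2}$ for all large $i$.

For a large integer $J$, let $i=\lceil(1-\ep)J\rceil$ and $\varrho=L^{i/2}$. Let $E_J$ be the event that
\begin{itemize}
\item $|M_{-n}|\leq\varrho$ for some $n\in[L^J,L^{J+1}]$,
\item $|M_{-L^i}|\leq i\varrho$, and $H_j$ holds for $i\leq j<J$.
\end{itemize}
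We will show that $\sum_J\BP(E_J)<\infty$.

The process $N_t=M_t-M_{-L^{J+1}}$, $t\geq-L^{J+1}$, is an $(\CF_t)$-martingale. Follow it up to time $-L^J$. Mark its initial position, and mark a new position whenever it is farther than $\varrho$ from the last mark. The set $\mathcal Z$ of marks is $\CF_{-L^J}$-measurable, and this part of the path stays within distance $\varrho$ of $\mathcal Z$. By optional stopping,
\[
\BE\,\#\mathcal Z\leq1+3L^{J+1}/\varrho^2\leq4L^{J+1-i}.
\]
For an $\CF_{-L^J}$-measurable $z$, apply Lemma \ref{l:block} successively for $j=i,\ldots,J-1$. Since $F\leq1$, we obtain
\[
\BE\Big[F\big((N_{-L^i}-z)/\varrho\big)\prod_{j=i}^{J-1}\ind_{H_j}\Big|\CF_{-L^J}\Big]\leq(C_0L^{-3/2})^{J-i}.
\]
On $E_J$, some $z\in\mathcal Z$ satisfies $|N_{-L^i}-z|\leq(i+2)\varrho$, and for this $z$ the value of $F$ is at least $e^{-J-3}$. Summing over $z\in\mathcal Z$,
\[
\BP(E_J)\leq4L\,e^{J+3}\,(C_0L^{-1/2})^{J-i}.
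\]
This is summable, because $J-i\geq\ep J-1$. Hence $|M_{-n}|\geq(n/L)^{(1-\ep)/2}$ for all large $n$, almost surely. As $\ep$ is arbitrary, this is the claimed rate.

It remains to pass to positive times. The map $S(w,z)=(Tw,z+\xi_1(w))$ is invertible and preserves the product $\mathfrak m$ of $\BP$ and Lebesgue measure. Let $U=\CX\times B_t$, and let $W$ be the set of points of $U$ whose strict backward orbit avoids $U$. The sets $S^nW$, $n\geq0$, are disjoint. By what we have just proved, they cover $U$ up to a null set. Thus
\[
\int_W\sum_{n\geq0}\ind_U\circ S^n\,d\mathfrak m=\mathfrak m(U)<\infty .
\]
So almost every point of $W$, and hence of $U$, visits $U$ only finitely often in the future. Taking $|z|\leq t/2$, we see that $|M_n|>t/2$ for all large $n$. Since $t$ is arbitrary, $|M_n|\to\infty$.
\end{proof}

\section{Corrector - Construction and Sublinearity}\label{s:corr}

In this section Assumption \ref{a:rev} is in force, and we prove Theorem \ref{t:rev}. Part (1) of Assumption \ref{a:gen} is immediate.

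\subsection{Construction}
$~$\\

We recall the usual construction; see \cite{Bi11}. Consider the $L^2$ space of the annealed law of $(\om,X_1)$. Let $-\chi_i(0,X_1)$ be the orthogonal projection of the $i$-th coordinate of $X_1$ on the closure of the gradients $h(\theta_{X_1}\om)-h(\om)$, $h\in L^\infty(Q)$. Gradients sum to zero around every cycle of the graph. By passing to an almost surely convergent subsequence, so does $\chi$. Since the graph is connected, $\chi$ extends to an additive covariant function on $\CP(\om)^2$.

Let $\Psi(x,y)=y-x+\chi(x,y)$. By reversibility, the orthogonality of $\Psi$ to gradients reads $\BE[h(\om)\Psi(0,X_1)]=0$. That is, $E_\om\Psi(0,X_1)=0$. Moreover the matrix in \eqref{e:var} equals
\begin{equation}\label{e:D}
D=\BE\big[\Psi(0,X_1)\Psi(0,X_1)^\top\big]=\BE\big[\Psi(0,X_1)X_1^\top\big].
\end{equation}

If $X_n=0$, then $\Psi(0,X_n)=0$. So Lemma \ref{l:env} and Theorem \ref{t:polya} show that the walk is transient when $D$ has rank at least $3$. If $D$ is invertible, we have also verified Assumption \ref{a:gen}(2), and only part (3) remains.

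\subsection{Sublinearity}
$~$\\

Assume that $D$ is invertible. The usual proofs of sublinearity sum $\chi$ along paths, and need moment bounds on the lengths and resistances of these paths. We have no such bounds, and use a compactness lemma instead. Its last step is Allard's strong constancy argument \cite{Al86}. For $z\in\BR^d$, let $[z]$ be the nearest point of $\CP(\om)$, with ties broken lexicographically.

\begin{lem}\label{l:cpt}
There is a constant $C$ such that the following holds for $Q$-almost every $\om$. Let $R_k\to\infty$, let $\eta<\infty$, and let $u_k:\CP(\om)\to[0,1]$ satisfy
\begin{equation}\label{e:energy}
\sum_{x\in B_{4R_k}}\sum_yc(x,y)\big(u_k(y)-u_k(x)\big)^2\leq\eta^2R_k^{d-2}.
\end{equation}
Then the functions $v_k(z)=u_k([R_kz])$ are precompact in $L^1(B_2)$, and every limit point $v$ satisfies $\int_{B_2}|\nabla v|\leq C\eta$ in the sense of measures.
\end{lem}

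\begin{proof}
We often drop the index $k$. Let $q(x,y)=c(x,y)D^{-1}\Psi(x,y)$. This vector valued flow is antisymmetric and satisfies $\sum_yq(x,y)=0$. Both $\sum_y|q(0,y)|^2/c(0,y)$ and $\sum_y|q(0,y)||y|$ are $Q$-integrable, and $\BE_Q\sum_yq(0,y)y^\top=I$ by \eqref{e:D}. Let $\phi$ be a smooth probability density supported in $B_1$, and let $\phi_\ell=\ell^{-d}\phi(\cdot/\ell)$. Define the matrix field
\begin{equation}\label{e:J}
J^u_\ell(z)=\sum_{x,y}u(x)\,q(x,y)(y-x)^\top\int_0^1\phi_\ell\big(z-x-s(y-x)\big)\,ds .
\end{equation}
Almost surely, this series converges absolutely and locally uniformly.

\emph{Step 1: the divergence is controlled by the energy.} Taking the divergence of each row,
\begin{align*}
\dv J_\ell^u(z)&=\sum_{x,y}u(x)q(x,y)\big[\phi_\ell(z-x)-\phi_\ell(z-y)\big]\\
&=\sum_y\phi_\ell(z-y)\sum_xq(y,x)\big(u(x)-u(y)\big).
\end{align*}
By the Cauchy--Schwarz inequality, \eqref{e:space} and \eqref{e:energy}, for large $R$ and all $\ell\leq R$,
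\begin{equation}\label{e:div}
\int_{B_{3R}}|\dv J^u_\ell|\leq C\eta R^{d-1}.
\end{equation}

\emph{Step 2: the field is close to $u([z])I$.} For the constant function $u=1$, the field $J^1_\ell$ is the convolution of $\phi_\ell$ with a stationary matrix valued measure. This measure has finite intensity, and its mean mass per unit cube is $I$. By the mean ergodic theorem,
\[
\sigma_\ell:=\BE_Q\int_{[0,1)^d}|J_\ell^1-I|\longrightarrow0\qquad(\ell\to\infty).
\]
Fix an integer $\ell$. Let $\Sigma(z)$ be the sum of the norms of the terms of $J_\ell^1(z)$. It is a stationary integrable field. Say that $x$ is $K$-linked to $z$ if $x$ is joined to $[z]$, inside $B(z,K)$, by a path of at most $K$ edges of conductance at least $1/K$. Let $\Sigma_K(z)$ be the part of $\Sigma(z)$ that comes from those $x$ which are not $K$-linked to $z$. Since the graph is connected, the mean of $\Sigma_K$ tends to $0$ as $K\to\infty$.

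Let $e(z)$ be the energy of $u$ on the edges inside $B(z,K)$. If $x$ is $K$-linked to $z$, then $|u(x)-u([z])|\leq K\sqrt{e(z)}$. Hence
\[
|J^u_\ell(z)-u([z])J^1_\ell(z)|\leq\Sigma_K(z)+\Sigma(z)\min\big\{1,K\sqrt{e(z)}\big\}.
\]
By \eqref{e:energy}, the average of $e$ over $B_{3R}$ is $O(R^{-2})$. By \eqref{e:space}, $\Sigma$ is uniformly integrable with respect to the normalized Lebesgue measures on the balls $B_{3R}$. So the average of the last term tends to $0$. Letting $k\to\infty$ and then $K\to\infty$, we obtain
\[
\limsup_{k\to\infty}R_k^{-d}\int_{B_{3R_k}}\big|J^{u_k}_\ell(z)-u_k([z])I\big|\,dz\leq C\sigma_\ell .
\]

\emph{Step 3: compactness.} Let $\ell_k\to\infty$ sufficiently slowly. Put $A_k(z)=v_k(z)I-J^{u_k}_{\ell_k}(R_kz)$ and $b_k(z)=R_k(\dv J^{u_k}_{\ell_k})(R_kz)$. These functions are bounded on $B_3$, and by Steps 1 and 2,
\[
\nabla v_k=b_k+\dv A_k,\qquad\|b_k\|_{L^1(B_3)}\leq C\eta,\qquad\|A_k\|_{L^1(B_3)}\to0 .
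\]
Let $\zeta$ be smooth, supported in the interior of $B_3$ and equal to $1$ on $B_2$. Then $\nabla(\zeta v_k)=\tilde b_k+\dv(\zeta A_k)$, where $\tilde b_k=\zeta b_k+v_k\nabla\zeta-A_k\nabla\zeta$ is bounded in $L^1$. Consequently
\[
\zeta v_k=\sum_a\mathcal K_a*\tilde b^a_k-\sum_{a,b}\mathcal R_a\mathcal R_b(\zeta A_k^{ab}),
\]
where $\mathcal K(z)=c_dz/|z|^d$ is the gradient of the Newtonian kernel and the $\mathcal R_a$ are the Riesz transforms. The first sum is precompact in $L^1(B_2)$, because $\mathcal K$ is locally integrable. The second sum tends to $0$ in measure, because $\mathcal R_a\mathcal R_b$ is of weak type $(1,1)$ \cite[Chapter I]{St93}. Since $0\leq v_k\leq1$, the sequence $v_k$ is precompact in $L^1(B_2)$. Along a convergent subsequence, $b_k$ tends to $\nabla v$ in the sense of distributions, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rev}]
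Fix a coordinate $i$ and write $\chi(x)=\chi_i(0,x)$. Let $a_R$ be a median of $\chi([z])$ over $z\in B_{2R}$. Given rational $\ep,\eta>0$, choose a bounded $h$ with
\[
\BE\big[(\chi(X_1)-h(\theta_{X_1}\om)+h(\om))^2\big]\leq\ep^2\eta^2,
\]
and put
\[
u_R(x)=\min\Big\{1,\frac{(\chi(x)-h(\theta_x\om)-a_R-\|h\|_\infty)^+}{\ep R}\Big\}.
\]
By \eqref{e:space}, for large $R$ this function satisfies \eqref{e:energy} with $C\eta$ in place of $\eta$. The function $u_R([Rz])$ vanishes on at least half of $B_2$, and hence so does each of its limit points $v$. By Lemma \ref{l:cpt} and the Poincar\'e inequality for functions of bounded variation, $\int_{B_2}v\leq C\eta$. For large $R$ we have $u_R=1$ wherever $\chi\geq a_R+2\ep R$. Therefore
\[
\limsup_{R\to\infty}\ \vol\{z\in B_2:\chi([Rz])\geq a_R+2\ep R\}\leq C\eta .
\]
Let $\eta\to0$, and repeat the argument for $-\chi$. We find that $(\chi([Rz])-a_R)/R\to0$ in measure on $B_2$.

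Comparing the scales $R$ and $R/2$ gives $a_R-a_{R/2}=o(R)$. Since $a_R$ is bounded for bounded $R$, it follows that $a_R=o(R)$. Finally, $[z]=x$ on the open unit cube centered at any $x\in\CP(\om)$. This proves Assumption \ref{a:gen}(3).
\end{proof}

\section{Quenched Local Limit Theorem}\label{s:llt}

\subsection{Proof of Theorem \ref{t:walk}}
$~$\\

Write $\Psi(x)=\Psi(0,x)$ and $M_n=\Psi(X_n)$. For $A\subset\Om_0$, let $A(\om)=\{x:\theta_x\om\in A\}$. Theorem \ref{t:mllt} describes the law of $\Psi(X_n)$. To return to $X_n$, we need to know that $\Psi$ is close to an isometry on a large set.

\begin{lem}\label{l:good}
For every $\ep>0$ there are a set $A\subset\Om_0$ with $P(A)\geq1-\ep$, a number $t_0$ and a nondecreasing function $\psi(t)=o(t)$ such that, for all $x,y\in A(\om)$,
\begin{enumerate}
\item[(a)] $|\chi(x,y)|\leq\psi(|x-y|)$;
\item[(b)] $\pi_\om(B(z,t))\leq(1+\ep)\vol(B_t)$ whenever $t\geq t_0$ and $|z-x|\leq t$.
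\end{enumerate}
In particular, for $P$-almost every $\om$, we have $\Psi(x)=x+o(|x|)$ as $x\to\infty$ in $A(\om)$.
\end{lem}

\begin{proof}
Let $\alpha=Q(\Om_0)$. Let $s_n(\om)$ be the least $s\geq0$ such that $|\chi(0,z)|>s$ holds for at most $\frac\alpha5\vol(B_n)$ points $z\in\CP(\om)\cap B_{2n}$. By Assumption \ref{a:gen}(3) and \eqref{e:space}, almost surely
\[
\frac{s_n}n\to0,\qquad\frac{\#(\CP(\om)\cap B_n)}{\vol(B_n)}\to\alpha,\qquad\sup_{|z|\leq t}\frac{\pi_\om(B(z,t))}{\vol(B_t)}\to1 .
\]
By Egorov's theorem, these limits are uniform on a set $A$ with $P(A)\geq1-\ep$. This gives (b).

Let $x,y\in A(\om)$ and $n=\max\{n_0,\lceil|x-y|\rceil\}$, where $n_0$ is a large constant. The set $\CP(\om)\cap B(x,n)$ has more than $\frac{2\alpha}5\vol(B_n)$ points and is contained in $B(y,2n)$. So it contains a point $z$ for which both $|\chi(x,z)|$ and $|\chi(y,z)|$ are at most $\sup_As_n=o(n)$. Additivity gives (a). The last assertion follows by fixing one point of $A(\om)$.
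\end{proof}

\begin{proof}[Proof of Theorem \ref{t:walk}]
Let $\nu_n(x)=\pi_\om(x)g_n(x)/\kappa_n$, where $\kappa_n$ is the normalizing constant. By \eqref{e:space}, $\kappa_n\to1$ and $\sum_x\nu_n(x)f(\theta_x\om)\to\BE_Pf$ for every bounded $f$. We will show that almost surely
\begin{equation}\label{e:goal}
\|\bar p^{\,n}(0,\cdot)-\nu_n\|_1\longrightarrow0 .
\end{equation}
This implies \eqref{e:llt}, because $p^n(0,\cdot)=r\bar p^{\,n}(0,\cdot)$ on $\CP_n(\om)$.

Fix $\ep\in(0,\frac12)$, take $A$ and $\psi$ from Lemma \ref{l:good}, and put $N=\lfloor\ep n\rfloor$. Below, $C$ depends only on $d$ and $D$, and $o(1)$ refers to $n\to\infty$ for a fixed typical $\om$.

\emph{Step 1: the image of $\nu_n$ under $\Psi$.} Choose $\ell\geq t_0$ so large that $t-\psi(t)\leq2\ell$ implies $t\leq3\ell$, and that $(1+\psi(3\ell)/\ell)^d\leq1+\ep$. Let $Y$ have law $\nu_n$, and let $U$ be independent and uniform in $B_\ell$. We claim that
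\begin{equation}\label{e:image}
\|\text{Law}(\Psi(Y)+U)-g_n\|_1\leq C\ep+o(1).
\end{equation}
The event $Y\notin A(\om)$ has probability at most $\ep+o(1)$. On its complement, $\Psi(Y)+U$ has the density
\[
h_n(z)=\frac1{\kappa_n\vol(B_\ell)}\sum_{x\in A(\om):\,|\Psi(x)-z|\leq\ell}\pi_\om(x)g_n(x).
\]
Suppose that $x_0$ and $x$ both appear in this sum. By (a), $|x-x_0|\leq3\ell$, and so $x$ lies within distance $\ell+\psi(3\ell)$ of $x_0+z-\Psi(x_0)$. By (b), the total $\pi_\om$-mass of the sites in the sum is at most $(1+\ep)^2\vol(B_\ell)$.

Each of these sites also satisfies $|x-z|\leq\tau(|z|)$, for a locally bounded function $\tau(t)=o(t)$ that depends on $\om$ but not on $n$. Hence $h_n\leq(1+\ep)^2\kappa_n^{-1}\tilde g_n$, where $\tilde g_n(z)$ is the supremum of $g_n$ over $B(z,\tau(|z|))$. Rescaling by $\sqrt n$ and using dominated convergence, we get $\|\tilde g_n-g_n\|_1\to0$. Thus $\int(h_n-g_n)^+\leq3\ep+o(1)$, and \eqref{e:image} follows.

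\emph{Step 2: coupling within a bounded distance.} Choose $m$ with $\ep_m\leq\ep^2$ in Theorem \ref{t:mllt}. For $1\leq j\leq N$, put
\[
\delta_j=\Delta^m_{n-j}+P_\om\big(X_{n-j}\notin A(\om)\big).
\]
By Lemma \ref{l:env}, \eqref{e:mllt} and \eqref{e:time},
\begin{equation}\label{e:delta}
\frac1N\sum_{j=1}^N\delta_j\leq2\ep+o(1).
\end{equation}
Let $G$ be an independent vector with density $g_m$, and choose $K$ so that $|G|\leq K$ with probability at least $1-\ep$. We have $\|g_{n-j+m}-g_n\|_1\leq C\ep+o(1)$, uniformly in $j\leq N$. By \eqref{e:image}, we can therefore couple $X_{n-j}$ and $Y$ so that, outside an event of probability at most $\delta_j+C\ep+o(1)$,
\[
\Psi(X_{n-j})+G=\Psi(Y)+U,\qquad|G|\leq K,\qquad X_{n-j}\in A(\om),\qquad Y\in A(\om).
\]
By (a), these relations imply $|X_{n-j}-Y|\leq R$, where $R=\sup\{t:t-\psi(t)\leq K+\ell\}$ is finite and deterministic.

\emph{Step 3: exact coupling.} Let $A'$ be the set of $\om\in\Om_0$ such that $\|\bar p^{\,k}(0,\cdot)-\bar p^{\,k}(y,\cdot)\|_1\leq\ep$ for all $y\in\CP(\om)\cap B_R$. By Lemma \ref{l:02}, we can fix $k$ so that $P(A')\geq1-\ep$. Then $\nu_n(A'(\om))\geq1-\ep-o(1)$. Markov kernels contract the total variation norm, so Step 2 gives
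\begin{equation}\label{e:exact}
\|\bar p^{\,n}(0,\cdot)-\nu_n\bar p^{\,j}\|_1\leq2\delta_j+C\ep+o(1),\qquad k\leq j\leq N .
\end{equation}

\emph{Step 4: $\nu_n$ is almost invariant.} Since $\pi_\om$ is invariant,
\[
\kappa_n(\nu_np^j-\nu_n)(y)=\sum_x\pi_\om(x)p^j(x,y)\big(g_n(x)-g_n(y)\big).
\]
This signed measure has total mass zero. Hence
\[
\|\nu_np^j-\nu_n\|_1\leq2\sum_{x,y}\nu_n(x)p^j(x,y)\Big(1-\frac{g_n(y)}{g_n(x)}\Big)^+ .
\]
If $|y-x|\leq\ep^{-1/6}\sqrt N\leq\ep^{1/3}\sqrt n$, then the last factor is at most $C\ep^{1/3}(1+|x|/\sqrt n)$. These pairs contribute at most $C\ep^{1/3}+o(1)$. To handle the other pairs, let
\[
W_J(\om)=\sup_{J'\geq J}\frac1{J'}\sum_{j=1}^{J'}P_\om\big(|X_j|>\ep^{-1/6}\sqrt{J'}\big).
\]
For large $J'$, if $X_j\in A(\om)$ and $|X_j|>\ep^{-1/6}\sqrt{J'}$, then $|M_j|>\frac12\ep^{-1/6}\sqrt{J'}$. By \eqref{e:time}, \eqref{e:clt} and Chebyshev's inequality, $\lim_JW_J\leq\ep+C\ep^{1/3}$ almost surely. So we can fix $J$ with $\BE_PW_J\leq C\ep^{1/3}$. After averaging over $j\leq N$, the remaining pairs contribute at most $2\sum_x\nu_n(x)W_J(\theta_x\om)$, which tends to $2\BE_PW_J$. Thus
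\begin{equation}\label{e:inv}
\frac1N\sum_{j=1}^N\|\nu_np^j-\nu_n\|_1\leq C\ep^{1/3}+o(1).
\end{equation}

Now average \eqref{e:exact} over $k\leq j\leq N-r$, and use \eqref{e:delta} and \eqref{e:inv}. This gives $\limsup_n\|\bar p^{\,n}(0,\cdot)-\nu_n\|_1\leq C\ep^{1/3}$, which proves \eqref{e:goal}.

For $d\geq3$, transience follows from Lemma \ref{l:env} and Theorem \ref{t:polya}, since $X_n=0$ implies $M_n=0$. Let $d\leq2$. The differences $X_{n+i}-X_n$, $i<r$, are tight under $\BP$. So \eqref{e:goal} and \eqref{e:space} show that $X_n/\sqrt n$ converges in law to $N(0,D)$ under $\BP$. The increments of $X$ are stationary and ergodic by the proof of Lemma \ref{l:env}. By Theorem \ref{t:cs}, $X_n=0$ infinitely often, almost surely.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{c:ex}]
In the first three cases Assumption \ref{a:rev} holds, so by Theorem \ref{t:rev} it is enough to show that $D$ is invertible.

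(1) All edges have the same conductance and $P=Q(\cdot|\Om_0)$. The induced shift $\om\mapsto\theta_{f_e(\om)e}\om$ preserves $P$ \cite[Section 2]{Ro10}. Apply Jensen's inequality in \eqref{e:var}, separately in each direction. The terms containing $h$ cancel, and we get
\[
v\cdot Dv\geq\frac1{2d}\sum_e(v\cdot e)^2(\BE_Pf_e)^2\geq\frac{|v|^2}d .
\]

(2) Keep only the edges $\{0,e_i\}$ in \eqref{e:var}, where $e_1,\ldots,e_d$ is the standard basis. The Cauchy--Schwarz inequality gives $v\cdot Dv\geq\sum_iv_i^2/\BE_Q[1/c(0,e_i)]$.

(3) Choose $a>0$ with $Q(c\geq a)>p_c(d)$. Keeping only the edges of the infinite cluster of $\{c\geq a\}$ in \eqref{e:var}, we bound $D$ from below by a positive multiple of the diffusion matrix of that percolation cluster. The latter is invertible \cite{BB07}.

(4) Assumption \ref{a:gen} holds with $\Psi(x,y)=y-x$. Ellipticity gives $\CP(\om)=\BZ^d$, irreducibility and the invertibility of $D$.
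\end{proof}

\section{Some Conjectures And Questions}\label{s:open}

Our transfer from the martingale to the walk uses that the martingale is a function of the position. This fails, for instance, for a tagged particle in the exclusion process.

\begin{ques}
Does the coupling statement of Theorem \ref{t:mllt} hold for every additive functional of a reversible ergodic Markov chain that satisfies the condition of \cite{KV86} and has an invertible limiting covariance?
\end{ques}

Summing \eqref{e:llt} over time suggests the behavior of the Green function, but the contribution of the exceptional sites has to be controlled.

\begin{conj}
Suppose that Assumption \ref{a:rev} holds, $d\geq3$ and $D$ is invertible. Then almost surely $\sum_np^n(0,x)\sim\pi_\om(x)\int_0^\infty g_t(x)\,dt$ as $x\to\infty$ in $\CP(\om)$, outside a set of density zero.
\end{conj}

The rate of escape in Theorem \ref{t:polya} is proved only for negative times.

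\begin{ques}
Can a stationary martingale whose covariance has rank at least three escape to infinity arbitrarily slowly along a subsequence of positive times?
\end{ques}

\section*{Appendix}

Here we prove Proposition \ref{p:weak}. Equip $\BZ\times\BR^d$ with the translation invariant metric given by $\|(j,x)\|=\max\{\sqrt{|j|},|x|\}$. A ball of radius $t$ has measure comparable to $t^d(1+t^2)$, so the measure is doubling. The map $w\mapsto W$ is convolution with the bounded kernel
\[
\mathsf K(j,x)=\ind_{\{j\geq0\}}\,\partial_a\partial_bg_{j+1/2}(x).
\]
We use the Calder\'on--Zygmund theorem for doubling metric measure spaces; see \cite[Chapter III]{CW71} and \cite[Chapter I]{St93}. It states that such an operator is of weak type $(1,1)$ if it is bounded on $L^2$ and satisfies H\"ormander's condition
\[
\sup_{y'}\int_{\|y\|\geq2\|y'\|}|\mathsf K(y-y')-\mathsf K(y)|\,dy<\infty .
\]

\begin{proof}[Proof of Proposition \ref{p:weak}]
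At spatial frequency $\xi$, the Fourier multiplier of the operator is bounded in absolute value by
\[
\sum_{j\geq0}|\xi|^2e^{-(j+1/2)|\xi|^2/2}=\frac{|\xi|^2}{2\sinh(|\xi|^2/4)}\leq2 .
\]
So the operator is bounded on $L^2$.

If $\|y'\|<1$, then $y'$ has no time component, and H\"ormander's integral is at most $\sum_j\|\nabla_x\mathsf K(j,\cdot)\|_1\leq C\sum_{j\geq0}(j+\frac12)^{-3/2}$. For the remaining case, note that for all $y=(j,x)$,
\[
|\nabla_x\mathsf K(y)|\leq\frac C{(1+\|y\|)^{d+3}},\qquad|\mathsf K(j+1,x)-\mathsf K(j,x)|\leq\frac C{(1+\|y\|)^{d+4}} .
\]
Let $\|y\|\geq2\|y'\|\geq2$. Move from $y$ to $y-y'$, first in space and then in time. All intermediate points have norm at least $\|y\|/2$, so the integrand is at most
\[
C\|y'\|\,\|y\|^{-d-3}+C\|y'\|^2\|y\|^{-d-4}.
\]
The integral of this function over $\|y\|\geq2\|y'\|$ is bounded by a constant.
\end{proof}

\end{document}
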